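\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{MThm}{Main Theorem}
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{Ques}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem*{ntt}{Notations}
\theoremstyle{remark}
\newtheorem{ex}[Thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\dv}{div}
\newcommand{\vvol}{\widehat{\mathrm{vol}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
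\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title[Picard numbers and volumes]
{Picard numbers and volumes of klt singularities
and Sasaki-Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rank of the class group of a klt singularity,
plus the number of exceptional divisors of log discrepancy at most one,
is at most a dimensional constant divided by the normalized volume.
The order of this bound is optimal.

The same bound holds for the Picard numbers of K-semistable
log Fano pairs and for the second Betti numbers of Sasaki-Einstein
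manifolds. The proof degenerates anticanonical cones to K-semistable
ones and shows that, if the volume is small, they collapse along a
fibration with birationally bounded fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a finite group $G\subset{\rm SL}(n,\C)$, the crepant divisors over
$\C^n/G$ correspond to the junior conjugacy classes \cite{IR},
so there are fewer than $|G|$ of them. For a general klt singularity,
the natural substitute for $|G|$ is $n^n/\vvol$, where $\vvol$ is the
normalized volume of \cite{Li18}. Indeed, this number bounds the order of
the local fundamental group \cite{XZ21}, and hence the torsion of the
class group. For Calabi-Yau cones this is Bishop's inequality on the
universal cover of the link.

Much less is known about the free part, i.e., about the second cohomology.
Comparison geometry does not help: lower bounds of the Ricci curvature and
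of the volume do not bound $b_2$ \cite{Per}.
He, Seong and Yau \cite{HSY} proposed to bound the volumes of toric
Calabi-Yau cones by the topology of crepant resolutions.
Moraga and S\"u\ss\ \cite[\S5]{MSu} deduced from the Blaschke-Santal\'o
inequality that the Euler number of a crepant partial resolution of a
Gorenstein \emph{toric} singularity is at most $C(n)/\vvol$.
For non-toric singularities and Fano varieties, the boundedness theorems
\cite{Jiang, LMS, XZ24} show that some function of the volume
bounds the Picard number, but they do not say how fast it grows
as the volume tends to zero.

In this paper, we determine the order of growth in all dimensions.
We work over $\C$, and boundaries have rational coefficients.

\begin{MThm}[cf., Theorem \ref{thm:main}, \S\ref{sec:ex}]
For each $n\ge 2$ there is a constant $C(n)$ such that the following hold.
\begin{enumerate}
\item Let $x\in(X,\Delta)$ be an $n$-dimensional klt singularity.
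Let $e$ be the number of exceptional divisors over $X$ of log discrepancy
at most $1$ whose centers contain $x$. Then
\[
\rank\Cl(\cO_{X,x})+e\le \frac{C(n)}{\vvol(x,X,\Delta)}.
\]
\item Let $(X,\Delta)$ be an $n$-dimensional log Fano pair with
$\alpha$-invariant $\alpha$. Let $e$ be the number of exceptional divisors
of log discrepancy at most $1$. Then
\[
\rank\Cl(X)+e\le \frac{C(n)}{\min\{\alpha,1\}^n\,(-K_X-\Delta)^n}.
\]
If $(X,\Delta)$ is K-semistable, the left hand side is at most
$C(n)/(-K_X-\Delta)^n$.
\item Every compact Sasaki-Einstein manifold $M$ of dimension $2n-1$
satisfies
\[
b_2(M)\le C(n)/\Vol(M).
\]
\end{enumerate}
The exponent of the volume is optimal in {\rm (1)} and {\rm (2)} for all
$n\ge2$, and in {\rm (3)} for all $n\ge3$.
\end{MThm}

The left hand sides of (1) and (2) are the (relative) Picard numbers of the
$\Q$-factorial terminal models. The constant does not depend on the
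coefficients of $\Delta$. We do not make it explicit.

The proof is by induction on the dimension. When the volume is small, we
find a fibration with birationally bounded fibers of dimension $r$ and of
size about $1/m$. Passing to its base multiplies the volume by at least
$m^r$ and divides the number to be counted by at most $m^r$, up to
constants. However, our construction of the fibration needs essentially
standard boundary coefficients, and the base does not have them.
So at each step we form the anticanonical cone and degenerate it to a
K-semistable, possibly irregular, cone. This restores the hypothesis and
does not decrease the Picard number.

The study of a Fano variety through the normalized volume of its cone
goes back to \cite{Li17}. The K-semistable degeneration of the cone was
used in place of the $\delta$-invariant by Odaka \cite{Od}, for the
properness of K-moduli. Our fibration is analogous to those attached to
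gaps between successive minima in \cite{AI}, and toroidal models of
bounded fibers were used by Birkar in \cite{BirF}.

\section{Preparation}\label{sec:prep}

\begin{ntt}
We write $a\lesssim b$ if $a\le Cb$ for a constant $C>0$ which depends only
on the dimension, and $a\lesssim_\delta b$ if $C$ may also depend on
$\delta$. For divisors, $P\preceq Q$ means that $CQ-P$ is big for such a
dimensional constant $C$. The center of a valuation is a closed subvariety.
\end{ntt}

\subsection{Divisors of small log discrepancy}\label{sec:rho}

A \emph{sub-pair} $(Y,\Delta)$ is a pair whose boundary need not be
effective. We replace it freely by its crepant pullbacks to higher models.
It is \emph{klt} if its log discrepancy function $A$ is positive.
In that case only finitely many exceptional divisors have $A\le1$
(\cite[2.36]{KM}). We often use two standard facts. If $(Y,\Delta)$ is
projective and klt, any nef and big $\Q$-divisor is $\Q$-linearly
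equivalent to some $D\ge0$ such that $(Y,\Delta+2D)$ is klt.
If $(Y,\Delta+2D_i)$ is klt for $i=1,2$, so is $(Y,\Delta+D_1+D_2)$.

Let $\K$ be a function field. An \emph{integral valuation} of $\K$ is
either the trivial valuation $0$, or $\ell\cdot\ord_E$ for a prime divisor
$E$ on a normal model and $\ell\in\Z_{>0}$. Its restriction to a subfield
is again integral. We set $A(\ell\cdot\ord_E)=\ell A(E)$ and $A(0)=0$.

\begin{defn}
Let $\cQ$ be a set of nontrivial integral valuations such that each
$g\in\K^\times$ has $v(g)=0$ for all but finitely many $v\in\cQ$. We set
\[
\Cl(\cQ):={\rm Coker}\Bigl(\K^\times\to\bigoplus_{v\in\cQ}\Z\Bigr),
\qquad \rho(\cQ):=\rank\Cl(\cQ).
\]
If $\cQ$ consists of prime divisors with $0<A\le1$, we also set
\[
N(\cQ):=\rho(\cQ)+\sum_{E\in\cQ}\Bigl(\frac1{A(E)}-1\Bigr).
\]
\end{defn}

Adding one element to $\cQ$ increases $\rho(\cQ)$ by $0$ or $1$.

For a point $x$ of a klt pair $(X,\Delta)$, let $\cP_x$ be the set of prime
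divisors over $X$ with $A\le1$ whose centers contain $x$.
Then $\rho(x):=\rho(\cP_x)$ is the left hand side of Main Theorem (1).
The group $\Cl(\cP_x)$ is the class group of a $\Q$-factorial terminal model
(\cite[1.4.3]{BCHM}) localized over $\cO_{X,x}$. By the base point free
theorem, a class which is numerically trivial on the fiber over $x$
is torsion.

The induction needs the following global objects.

\begin{defn}\label{def:exc}
A projective sub-pair $(Y,\Delta)$ is \emph{exceptional} if
$L:=-(K_Y+\Delta)$ is nef and big, and $(Y,\Delta+D)$ is klt for every
effective $D\sim_\Q L$. We then set
\[
\cP:=\{E\mid A(E)\le1\},\qquad
O:=\{g\in\K\mid \ord_E(g)\ge0\text{ for all }E\in\cP\}.
\]
For a maximal ideal $\fm\subset O$, we let $\cP_\fm$ be the set of
$E\in\cP$ such that $\{g\in O\mid\ord_E(g)>0\}\subset\fm$.
\end{defn}

If $\Delta\ge0$, then $O=\C$ and $\cP_\fm=\cP$. In dimension $d$ we always
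have $(L^d)\le d^d$, since otherwise some $D$ would have multiplicity
greater than $d$ at a general point.

\subsection{Normalized volume}

For a closed point $x$ of an $n$-dimensional klt pair,
$\vvol(x)=\vvol(x,X,\Delta)$ is the infimum of $A(v)^n\vol(v)$ over the
valuations $v$ centered at $x$. It is positive \cite{Li18} and at most
$n^n$ \cite[Theorem A.4]{LiuXu}.

\begin{Thm}[\cite{Blum, Xu, XZ21, LX, XZ25, XZ24}]\label{thm:SD}
Let $x\in\Spec R$ be a klt singularity.
\begin{enumerate}
\item The infimum is attained by a quasi-monomial valuation $w$,
unique up to scaling.
\item The ring ${\rm gr}_wR$ is finitely generated, and its spectrum is a
K-semistable Fano cone. That is, it is klt and the valuation $\wt_\xi$ of
the induced Reeb vector $\xi$ is the minimizer at the vertex. The vertex has
normalized volume $\vvol(x)$. Sufficiently small rational perturbations
of $w$ have the same graded ring.
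\item K-semistable Fano cones of fixed dimension, with normalized volume
bounded away from zero, form a bounded family.
\end{enumerate}
\end{Thm}

\subsection{Tools from birational geometry}

\begin{Thm}\label{thm:tools}
\begin{enumerate}
\item\label{siu} {\rm (Siu, \cite[2.2.15]{Laz})} If $P$ and $Q$ are nef on a
projective $d$-fold and $(Q^d)>d\,(Q^{d-1}\cdot P)$, then $Q-P$ is big.
\item\label{bir} {\rm (\cite[Theorem 1.1]{Bir23})} Let $Y$ be projective and
$\frac12$-lc. Let $P$ be a nef and big integral divisor with $P-K_Y$
pseudo-effective. Then $|jP|$ is birational for some $j\lesssim1$.
\item\label{cx} {\rm (\cite[Theorem 2]{MSv})} If $x\in(X,\sum b_iB_i)$ is an
lc germ, then $\sum b_i\le\dim X+\rank\Cl(\cO_{X,x})$.
\item\label{wp} {\rm (\cite[Theorem III]{Vie}, applied to a cyclic cover)}
Let $f\colon Y\to Z$ be a surjection of smooth projective varieties.
Let $P$ be an integral divisor with $P\sim_\Q K_Y+B$, where $(Y,B)$ is a log
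smooth klt pair. Then $f_*\cO_Y(P)\otimes\cO_Z(-K_Z)$ is weakly positive.
\item\label{cbf} {\rm (\cite[Theorem 0.2]{Amb})} Let $f\colon Y\to Z$ be a
contraction of projective varieties, and $(Y,\Theta)$ a log smooth klt
sub-pair. Suppose $K_Y+\Theta\sim_\Q f^*P$ and
$f_*\cO_Y(\lceil-\Theta\rceil)$ has rank one. Then, on a sufficiently high
model $Z$, we have $P\sim_\Q K_Z+\Theta_Z+M_Z$, where $M_Z$ is nef and
\[
A_{Z,\Theta_Z}(F)=\min\{A_{Y,\Theta}(E)/\ell\mid
\ord_E|_{\C(Z)}=\ell\cdot\ord_F\}
\]
for every prime divisor $F$ over $Z$.
\item\label{adk} {\rm (\cite[Theorem 1.1]{ADK})} After birational
modifications, a surjection of projective varieties becomes a toroidal
morphism $(\cY,\cD)\to(S,\partial S)$ of smooth projective varieties with snc
boundaries. We can arrange that $\cY\setminus\cD$ embeds in any given dense
open subset of the original source.
\end{enumerate}
\end{Thm}

\begin{lem}\label{lem:BAB}
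Let $P$ be a semiample and big $\Q$-divisor on a smooth projective variety
$Y$ such that $K_Y+P$ is not pseudo-effective. Then a higher model of $Y$ has
a fibration whose general fiber $Y_z$ is rationally connected, has dimension
$r\ge1$, and satisfies $(P^r\cdot Y_z)\lesssim1$.
\end{lem}

\begin{proof}
Represent $P$ by a general effective divisor with small coefficients.
The $(K_Y+P)$-MMP ends with a Mori fiber space \cite{BCHM}. Its general fiber
is a $\frac12$-lc Fano variety, whose anticanonical volume is at least
$(P^r\cdot Y_z)$. It is rationally connected by \cite{Zhang} and bounded
by \cite[Theorem 1.1]{Bir21}.
\end{proof}

\begin{lem}\label{lem:Cartier}
Let $P$ be a semiample and big $\Q$-divisor on a smooth projective $d$-fold
$Y$. Let $g_1,\dots,g_d$ be algebraically independent rational functions,
and let $G$ be the sum of their zero and polar divisors. Then
$Q:=K_Y+\lceil P\rceil+2G$ satisfies $h^0(Q)\ge(P^d)/d!$.
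\end{lem}

\begin{proof}
A general reduction to an algebraically closed field of characteristic $p$
preserves $h^0(Q)$, $(P^d)$, the semiampleness of $P$, and the nonvanishing
of $\kappa:=\bigwedge_i d\log g_i$. So we work over such a field.

For $q=p^e$, each rational function is uniquely written as
$s=\sum_{\beta}s_\beta^q\,g^\beta$, where $\beta\in\{0,\dots,q-1\}^d$.
The iterated Cartier operator $\mathcal C^e$ sends $sg^{-\beta}\kappa$ to
$s_\beta\kappa$. For every rational $d$-form $\varphi$ and prime divisor $E$,
\[
1+\ord_E\mathcal C^e(\varphi)\ge(1+\ord_E\varphi)/q.
\]
The form $\kappa$ has only simple poles, which lie in $G$. It follows that
$s_\beta\kappa\in H^0(Q)$ whenever $s\in H^0(\lfloor qP\rfloor)$.
The semilinear map $s\mapsto(s_\beta)_\beta$ is injective, so
$h^0(\lfloor qP\rfloor)\le q^dh^0(Q)$. Now let $q\to\infty$.
\end{proof}

\subsection{Anticanonical cones}\label{sec:cones}

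For a rational top form $\omega$, we let $A_\omega$ be the log discrepancy
function with $A_\omega(E)=1+\ord_E\omega$.

\begin{defn}
An \emph{anticanonical cone} is a klt variety $\Spec R$, where
$R=\bigoplus_{j\ge0}R_j$ is graded and the canonical module is freely
generated by a form $\Omega$ of degree one. We allow $R_0\neq\C$.
\end{defn}

Let $\dim R=d+1$ and let $\K$ be the degree zero part of $\Frac R$.
Then $\Frac R=\K(t)$ with $\deg t=1$, and $\Omega=dt\wedge\omega$ for a
$d$-form $\omega$ of $\K$. Setting $t=\omega^{-1}$, we regard $s\in R_j$ as a
rational section of $-jK_Y$ on any model $Y$ of $\K$. For $j>0$, we let $A_s$
be the log discrepancy function of $(Y,\frac1j\dv(s))$.

Let $v$ be a quasi-monomial or trivial valuation of $\K$ and $a\in\mathbb R$.
We denote by $(v,a)$ the $\G_m$-invariant extension of $v$ to $\K(t)$ which
takes the value $a-A_\omega(v)$ on $t$. Every invariant quasi-monomial
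valuation has this form, and
\begin{equation}\label{eq:va}
A_\Omega(v,a)=a,\qquad (v,a)(s)=j\,(a-A_s(v))\quad(s\in R_j,\ j>0).
\end{equation}
In particular, the invariant prime divisors with $A_\Omega=1$ are exactly the
$(v,1)$ with $v$ integral.

\begin{lem}\label{lem:rhocone}
Let $x\in\Spec R$ be a $\G_m$-fixed closed point. Let $\cV_x$ be the set of
nontrivial integral valuations $v$ of $\K$ with $(v,1)\in\cP_x$.
Then $\rho(x)=\rho(\cV_x)$.
\end{lem}

\begin{proof}
The exceptional members of $\cP_x$ are finite in number, hence invariant.
The non-invariant members come from primes of the principal ideal domain
$\K[t^{\pm1}]$. So $\Cl(\cP_x)$ is generated by the $(v,1)$ with
$v\in\cV_x\cup\{0\}$. If the divisor of $g$ is invariant near $x$, then by
Nakayama's lemma $g$ is a homogeneous element times a unit of the local ring.
So the relations come from homogeneous elements. Since $(0,1)(s)=\deg s$, the
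relation given by $t$ eliminates the generator $(0,1)$, and what remains is
$\Cl(\cV_x)$.
\end{proof}

\section{The linear bound}

We prove the following more precise statements together.

\begin{Thm}\label{thm:main}
For every $d\ge0$, the following hold.
\begin{enumerate}
\item[$({\rm A}_d)$] If $x$ is a $\G_m$-fixed closed point of an
anticanonical cone of dimension $d+1$, then $\rho(x)\lesssim1/\vvol(x)$.
\item[$({\rm B}_d)$] For a $d$-dimensional exceptional sub-pair and a
maximal ideal $\fm\subset O$, we have $N(\cP_\fm)\lesssim1/(L^d)$.
\item[$({\rm C}_d)$] For a $d$-dimensional klt singularity
$x\in(X,\Delta)$, we have $N(\cP_x)\lesssim1/\vvol(x,X,\Delta)$.
\end{enumerate}
\end{Thm}

The case $d=0$ is trivial. In \S\ref{sec:red} we show that $({\rm A}_d)$
implies $({\rm B}_d)$ and $({\rm C}_d)$. In
\S\ref{sec:deg}--\S\ref{sec:count} we deduce $({\rm A}_d)$ from the
statements $({\rm B}_k)$ with $k<d$.

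\subsection{Reduction to anticanonical cones}\label{sec:red}

\begin{prop}
$({\rm A}_d)$ implies $({\rm B}_d)$ and $({\rm C}_d)$.
\end{prop}

\begin{proof}
We treat the two cases together. In case (B), put $\theta=(L^d)$.
In case (C), let $\theta$ be the normalized volume. Shrink $X$ so that
$X=\Spec O$ and $K_X+\Delta\sim_\Q0$. Let $\fm$ be the given point, and let
$\cP$ be the set of divisors over $X$ with $A\le1$. We must show
$N(\cP_\fm)\lesssim1/\theta$.

\emph{Step 1.} We construct a $\Q$-factorial klt pair $(W,\Theta)$ with
$K_W+\Theta\sim_\Q0$ and a projective contraction $W\to\Spec O$, such that the
prime divisors of $W$ are exactly the members of $\cP$, and
$\Theta-\sum_{E\in\cP}(1-A(E))E$ is effective and relatively big.

In case (C), take a terminal model. In case (B), take a log resolution $Y$
which contains all members of $\cP$. Blowing up further, we find
$0\le D\sim_\Q L$ with small coefficients, containing a general ample
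$\Q$-divisor, such that $\Delta+D$ is snc and has the same negative components
as $\Delta$. These components are the divisors of $Y$ which are not in $\cP$.
Write $\Delta+D=\Theta^+-\Theta^-$ with the positive and negative parts.
By \cite{BCHM}, $K_Y+\Theta^+\sim_\Q\Theta^-$ has a good minimal model, and
only components of $\Theta^-$ are contracted. On this model $\Theta^-$ is
semiample. So the complement $W$ of its support is projective over an affine
variety, and we take $\Theta=\Theta^+|_W$.

\emph{Step 2.} Put $\ell_E=\lfloor1/A(E)\rfloor$ and
$\Delta_W=\sum_{E\in\cP}(1-1/\ell_E)E\le\Theta$. Define
\[
R=\bigoplus_{j\ge0}H^0\bigl(W,\lfloor-j(K_W+\Delta_W)\rfloor\bigr)
\subset\K[t].
\]
It is normal and finitely generated (\cite[1.3.2]{BCHM}). By bigness,
$\Frac R=\K(t)$ and $R_j\ne0$ for all large $j$. The ring $R$ is cut out in
$\K[t^{\pm1}]$ by the valuations $(0,1)$ and $(\ell_E\ord_E,1)$. Hence
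$\Omega=dt\wedge\omega$ has neither zeros nor poles on $\Spec R$.

Take a sufficiently divisible $q$ and $s_\Theta\in R_q$ with
$\dv(s_\Theta)=q\Theta$. If a nontrivial $(v,a)$ has a center on $\Spec R$,
then $v$ has a center on $W$. By \eqref{eq:va}, either
$a\ge A_{W,\Theta}(v)>0$, or $v=0$ and $a>0$. Thus $\Spec R$ is an
anticanonical cone. The same formula shows that
$(\Spec R,\frac1q\{s_\Theta=0\})$ is lc.

Let $x$ now be the point $\fm+R_{>0}$. The set $\cV_x$ contains
$\ell\cdot\ord_E$ for $E\in\cP_\fm$ and $1\le\ell\le\ell_E$. So Lemma
\ref{lem:rhocone} gives
\[
\rho(\cP_\fm)+\sum_{E\in\cP_\fm}(\ell_E-1)\le\rho(x).
\]
Each $(\ord_E,1)$ is either exceptional over $\Spec R$, or has coefficient at
least $1-A(E)$ in $\frac1q\{s_\Theta=0\}$. So Theorem
\ref{thm:tools} \eqref{cx} gives
$\sum_{E\in\cP_\fm}(1-A(E))\le d+1+\rho(x)$. Since
$1/A(E)-1\le2(\ell_E-1)+2(1-A(E))$, we obtain
$N(\cP_\fm)\lesssim1+\rho(x)$.

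\emph{Step 3.} As $\theta\lesssim1$, it remains to show $\vvol(x)\ge\theta$.
The minimizer at $x$ is unique, hence invariant, so we write it as $w=(v,a)$.
For $j$ divisible by $q$, there is a subspace $S_j\subset R_j$ of dimension at
least $(\theta-o(1))j^d/d!$ whose nonzero elements satisfy $A_s(v)\ge0$.
In case (B), take $S_j=H^0(Y,jL)$. In case (C), take $s_\Theta^{j/q}$ times a
linear complement of $\{g\mid v(g)>jA(v)\}$ in $O$.

Fix nonzero homogeneous $e_1,\dots,e_q\in R$ whose degrees represent all
residues modulo $q$. The spaces $e_iS_j$ with $j\le p$ lie in distinct
degrees, and their sum has dimension at least
$(\theta-o(1))p^{d+1}/(d+1)!$. By \eqref{eq:va}, $w\le ap+O(1)$ on the nonzero
elements of this sum. Hence $a^{d+1}\vol(w)\ge\theta$.
\end{proof}

\subsection{Degeneration to K-semistable cones}\label{sec:deg}

\begin{prop}\label{prop:deg}
To prove $({\rm A}_d)$, we may assume that $\Spec R$ is a K-semistable Fano
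cone with vertex $x$, for a torus $T$ which contains the given $\G_m$.
We may also assume that $\vvol(x)$ is less than any given positive
dimensional constant.
\end{prop}

\begin{proof}
Let $X=\Spec R$, let $w$ be the minimizer, and let $x'$ be the vertex of
$X'=\Spec{\rm gr}_wR$. Since $w$ is $\G_m$-invariant, so are its rational
perturbations. Thus there is an invariant prime divisor $E$ with the same
graded ring. Its extended Rees algebra gives a degeneration
$\cX\to\A^1_\tau$ of $X$ to $X'$. The form $\tau^{-A(E)}\Omega\wedge d\tau$
generates $\omega_{\cX}$ and has degree one for the original grading.
By adjunction, $X'$ is an anticanonical cone. Since $\vvol(x')=\vvol(x)$, the
first assertion follows from
\[
\rho(x\in X)\le\rho(x'\in\cX)\le\rho(x'\in X').
\]

For the first inequality, let $\gamma\in\cX$ be the generic point of
$\{x\}\times\G_m$. It specializes to $x'$, so
$\cP_\gamma\subset\cP_{x'}(\cX)$. The pullback
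$\Cl(\cP_x)\to\Cl(\cP_\gamma)$ is injective, as we see by restricting to a
general value of $\tau$.

For the second, note that $(\cX,X')$ is plt by inversion of adjunction.
So no crepant exceptional divisor of $\cX$ has its center in $X'$.
Let $\widetilde{\cX}$ be a $\Q$-factorial terminal model, with central fiber
$\widetilde X'$. Then $\widetilde X'$ is normal and birational to $X'$.
By adjunction, all its divisors have log discrepancy at most $1$ over $X'$.
The varieties $\widetilde{\cX}$ and $\widetilde X'$ have the same fiber over
$x'$. By \S\ref{sec:rho}, the restriction of line bundles from
$\widetilde{\cX}$ to $\widetilde X'$, localized at $x'$, therefore has torsion
kernel. This gives the inequality.

Finally, a resolution of a projective closure of $X'$ contains all members of
$\cP_{x'}(X')$, so its Picard number bounds $\rho(x'\in X')$. The second
assertion now follows from Theorem \ref{thm:SD} (3).
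\end{proof}

We keep these assumptions until the end of \S\ref{sec:count}.

\subsection{Truncation by the Reeb vector}

We cut $R$ down to a projective model of $\K$. Its boundary has standard
coefficients, apart from one divisor created by the cut.

\begin{prop}\label{prop:cut}
There is a projective klt sub-pair $(V,\Delta)$ with function field $\K$,
such that $L:=-(K_V+\Delta)$ is ample and the following hold for
$A=A_{V,\Delta}$.
\begin{enumerate}
\item\label{cut1} $\vvol(x)\lesssim(L^d)\lesssim\vvol(x)$.
\item\label{cut2} $\ord_E(D)\lesssim A(E)$ for all $E$ and all effective
$D\sim_\Q L$.
\item\label{cut3} $\Delta=B-\Xi$, where the nonzero coefficients of $B$ lie
in $[\frac12,1]$, and $\Xi$ is effective and supported on
$\lfloor B\rfloor$, and $2L-\Xi$ is pseudo-effective.
\item\label{cut4} $A(v)\le1$ whenever $(v,1)$ has a center on $\Spec R$.
\end{enumerate}
\end{prop}

\begin{proof}
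Put $n=d+1$. Normalize $\wt=\wt_\xi$ so that $\Omega$ has weight one.

\emph{Step 1: consequences of minimality.}
Let $g\in R$ be nonconstant and $T$-homogeneous. Let $w$ be a $T$-invariant
divisorial valuation with a center on $\Spec R$. Consider the valuation
$w_\epsilon$ which equals $\wt+\epsilon w$ on $T$-homogeneous elements
(the twist of \cite{Li22}). It has log discrepancy $1+\epsilon A_\Omega(w)$.
Lift a homogeneous basis of $R/(g)$ to $R$ and multiply it by the powers of
$g$. Counting with the resulting basis of $R$, we get
\[
\vol(w_\epsilon)\le\frac{\vol(\wt)}{1+\epsilon w(g)/\wt(g)}.
\]
Since $\wt$ is the minimizer, letting $\epsilon\to0$ gives
$w(g)\le n\wt(g)A_\Omega(w)$. Hence $\lct(g)\ge1/(n\wt(g))$. Taking $w=(0,1)$,
we also get $\deg g\le n\wt(g)$.

Next, some $T$-homogeneous $s_0$ satisfies $\wt(s_0)<2\deg s_0$. Otherwise
$\wt-\frac12\deg\ge\frac34\wt$ would define a valuation of log discrepancy
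$\frac12$, with normalized volume at most $(\frac23)^n\vvol(x)$.

Now replace $\xi$ by a nearby rational vector with the same normalization,
changing the weights by a factor at most $2$. Using the semicontinuity of
$\lct$, we have for all nonconstant $\wt$-homogeneous $g$
\begin{equation}\label{eq:min}
\lct(g)\ge\frac1{2n\wt(g)},\qquad\text{and}\qquad
\wt(s_0)\le4\deg s_0 .
\end{equation}
Also, $\deg\le2n\wt$ on $T$-homogeneous elements.

\emph{Step 2: valuations without a center.}
Let $w$ be a rational multiple of a divisorial valuation of $\Frac R$.
Let $\mu\ge0$ be the least number with $w\ge-\mu\wt$ on $\wt$-homogeneous
elements. We claim that, for nonzero $g\in R$ with all weights at most $p$,
\begin{equation}\label{eq:izumi}
w(g)\le2np\,(A_\Omega(w)+\mu).
\end{equation}
Choose $\nu>0$ such that $\nu\wt$ is integral. Let
$\widetilde R\subset R[\tau]$ be generated by $\tau$ and the elements
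$\tau^{\nu\wt(g')}g'$ with $g'$ homogeneous. Then
$\Spec\widetilde R\simeq\Spec R\times\A^1$. The Gauss extension
$\widetilde w$ of $w$ with $\widetilde w(\tau)=\mu/\nu$ has a center on it.
Its log discrepancy for the boundary $\{\tau=0\}$ is computed by
$\tau^\nu\Omega\wedge d\log\tau$, so it equals $A_\Omega(w)+\mu$.
In particular this number is nonnegative.

Let $b\le p$ be the top weight of $g$. Then
$\widetilde g=\tau^{\nu b}g\in\widetilde R$ restricts on $\{\tau=0\}$ to the
top weight part of $g$. By \eqref{eq:min} and inversion of adjunction, the
boundary $\{\tau=0\}+\frac1{2np}\{\widetilde g=0\}$ is lc near $\{\tau=0\}$.
It is invariant under the scaling of $\tau$, so it is lc everywhere.
Since $w(g)\le\widetilde w(\widetilde g)$, we get \eqref{eq:izumi}.

\emph{Step 3: the model.} Put $M=16n+4$ and
\[
\cL_j=\{s\in R_j\mid\text{all weights of $s$ are at most }Mj\},\qquad
V=\Proj\bigoplus_j\cL_j .
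\]
The ring $\cL=\bigoplus\cL_j$ is normal and finitely generated, and
$\cL_0=\C$. Every element of $R$ lands in $\cL$ after multiplication by a
power of $s_0$, so $\Frac\cL=\Frac R$. For divisible $j$, let $j\Delta$ be
the fixed part of the divisors $\dv(s)$ on $V$, where $s\in\cL_j$.
Then $L=\cO_V(1)$ and
\[
A(v)=\max\{A_s(v)\mid s\in\cL_j\setminus\{0\},\ j>0\}.
\]
With \eqref{eq:va}, this gives \eqref{cut4}.

For \eqref{cut1}, the elements of $R$ of weights at most $p$ form a space of
dimension comparable to $\vvol(x)p^{d+1}$. This space contains $\cL_j$ for
all $j\le p/M$, which gives the upper bound. Its degrees are at most $2np$, so
one of its graded pieces has dimension $\gtrsim\vvol(x)p^d$. A power of $s_0$
multiplies that piece into some $\cL_j$ with $j=2np+O(1)$. This gives the
lower bound.

For \eqref{cut2}, apply Step 2 to $w=(\ord_E,A(E))$. For $s\in\cL_j$, the
number $w(s)\ge0$ is the order along $E$ of the corresponding member of
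$|jL|$. If $g\in R$ is $T$-homogeneous, then $g^es_0^i\in\cL$ whenever
$i\deg s_0=e\wt(g)/(M-4)$. Applying \eqref{eq:izumi} to $s_0$, we get
\[
w(g)\ge-\frac ie\,w(s_0)\ge-\frac12\wt(g)\,(A(E)+\mu).
\]
Hence $\mu\le\frac12(A(E)+\mu)$, that is, $\mu\le A(E)$. Now
\eqref{eq:izumi} gives $w(s)\le4nMjA(E)$ for $s\in\cL_j$. This proves
\eqref{cut2}. Since $L$ is ample, it also shows $A(E)>0$.

For \eqref{cut3}, note that $\cL$ is cut out in $R$ by the valuation
$M\deg-\wt$, which has the form $(v_\infty,M-1)$. So every height one prime
of $\cL$ comes from this valuation or from a height one prime of $R$.
A prime divisor $E\subset V$ gives such a prime, whose valuation is
proportional to $(\ord_E,A(E))$. If it comes from $R$, then $A(E)=1/\ell$ for
an integer $\ell$, and we put $E$ in $B$ with coefficient $1-1/\ell$.
There is at most one other divisor $E_\infty$. If it exists, we put it in $B$
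with coefficient $1$ and set $\Xi=A(E_\infty)E_\infty$. Otherwise $\Xi=0$.
In the former case, the divisor $D_0\sim_\Q L$ defined by $s_0$ has
$v_\infty(D_0)\ge M-4\ge\frac12(M-1)=\frac12A(v_\infty)$, so $\Xi\le2D_0$.
\end{proof}

\subsection{The collapsing fibration}

From now on, $(Y,\Delta_Y)$ denotes a sufficiently high log resolution of
$(V,\Delta)$. For a divisor $D$ on $Y$, we set
\[
\deg_LD:=(D\cdot L^{d-1})/(L^d).
\]
It vanishes on divisors exceptional over $V$. By Theorem
\ref{thm:tools} \eqref{siu}, a nef divisor $P$ with $\deg_LP\le a$ satisfies
$P\preceq aL$. The \emph{height} $h(g)$ of $g\in\K$ is $\deg_L$ of its polar
divisor. The height of a sum, product or quotient is at most the sum of the
heights.

Let $m$ be the least positive integer such that $K_Y+mL$ is big.
Proposition \ref{prop:cut} \eqref{cut3} gives $\deg_LK_Y+\deg_LB\le1$, while
$\deg_LK_Y\ge-m$. Therefore
\begin{equation}\label{eq:degs}
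\deg_LK_Y\le1,\qquad\deg_L({\rm Supp}\,\Delta_Y)\lesssim m,\qquad
\deg_L\lceil-\Delta_Y\rceil\le2.
\end{equation}

\begin{lem}\label{lem:H}
There is a base point free divisor $H$ on $Y$ which defines a birational
morphism and satisfies $H\preceq mL\preceq H$.
\end{lem}

\begin{proof}
Represent $L$ by $-K_Y-\Delta_Y$ and put $P=2K_Y+\lceil2mL\rceil$. Then
$P\sim_\Q2(K_Y+B')$, where $B'$ is the sum of
$\frac12(\lceil2mL\rceil-2mL)$ and a general member of $|mL|_\Q$ with small
coefficients. The pair $(Y,B')$ is $\frac12$-lc and of log general type.
On its minimal model, $P$ is integral, nef and big, and
$P-K\sim_\Q\frac12P+B'$ is big. By Theorem \ref{thm:tools} \eqref{bir}, $|jP|$
is birational for some $j\lesssim1$. By \eqref{eq:degs},
$\deg_LP\lesssim m$.

Apply Lemma \ref{lem:Cartier} to $mL$, with $g_i$ ratios of sections of $jP$.
We get a divisor $Q$ with $\deg_LQ\lesssim m$ and $h^0(Q)\gtrsim m^d(L^d)$.
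Let $H$ be the moving part of $|jP+Q|$, made free by blowing up.
Then $\deg_LH\lesssim m$, so $H\preceq mL$. Moreover,
\[
(H^d)\ge\max\{1,h^0(Q)-d\}\gtrsim m^d(L^d)\gtrsim(H^{d-1}\cdot mL).
\]
Siu's inequality now gives $mL\preceq H$.
\end{proof}

In particular $m^d(L^d)\gtrsim1$. By Propositions \ref{prop:deg} and
\ref{prop:cut} \eqref{cut1}, \emph{we may assume that $m$ is larger than any
given dimensional constant.}

General sections of $H$ give a morphism $Y\to\PP^{d+1}$ which is birational
onto its image. Let $y=(y_1,\dots,y_{d+1})$ be its affine coordinates. They
generate $\K$ and have heights $\lesssim m$.

Let $f\colon Y\to Z$ be a contraction onto a smooth projective variety, with
function field $\K_Z$. Put $k=\dim Z$ and assume $r:=d-k\ge1$. We allow $Z$ to
be a point, and we replace $Y$ and $Z$ freely by higher models. For a tuple
$y'$ in $\K$ which contains $y$, let $X_{y'}$ be the closure of the point
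$y'$ in affine space over $\K_Z$. It is geometrically integral.
The polynomials of degree at most $\deg X_{y'}$ which vanish at $y'$ cut it
out set-theoretically. Let $c(y')$ be the tuple of coefficients of the
reduced echelon basis of this space of polynomials. We set
\[
\delta:=\deg X_y=(H^r\cdot Y_z),
\]
where $Y_z$ is a general fiber. Let $\lambda$ be the pullback to $Z$ of the
hyperplane class under the map $(1:c(y))$. If $k=0$, we set $(\lambda^k)=1$.

\begin{lem}\label{lem:heights}
\begin{enumerate}
\item\label{h1} The map $(1:c(y))$ is birational onto its image. Let $Z_1$ be
$Z$ itself or a general fiber of a fibration of $Z$, of dimension $k_1$. Then
$(H^{r+k_1}\cdot f^{-1}Z_1)\lesssim_\delta(\lambda^{k_1}\cdot Z_1)$.
\item\label{h2} If $y'$ has at most $d+2$ entries, all of height
$\lesssim m$, then $\deg X_{y'}\lesssim_\delta1$. The entries of $c(y')$ have
heights $\lesssim_\delta m+\max\{0,-\deg_Lf^*K_Z\}$.
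\end{enumerate}
\end{lem}

\begin{proof}
\eqref{h1} The variety $X_y$ is defined over $\K_1=\C(c(y))$. So $\K_1(y)=\K$
and $\K_Z$ are linearly disjoint over $\K_1$, which forces $\K_1=\K_Z$.
In the space with coordinates $(c,y)$, the image of $f^{-1}Z_1$ is a component
of the subset of $c(Z_1)\times\A^{d+1}$ defined by equations of degree at most
$\delta+1$. The estimate follows from B\'ezout's theorem and projection to the
coordinates $y$.

\eqref{h2} The polar divisors of the entries are $\preceq H$, which bounds
$\deg X_{y'}$. We may assume that $y_1,\dots,y_r$ is a transcendence basis
over $\K_Z$. Let $\partial_1,\dots,\partial_r$ be the dual derivations. Their
field of constants is $\K_Z$. For $g\in\K$, the function $\partial_ig$ is the
ratio of two relative $r$-forms. Both are sections of $K_Y-f^*K_Z$ plus twice
the polar divisors of $g,y_1,\dots,y_r$. By \eqref{eq:degs},
\[
h(\partial_ig)\lesssim h(g)+m+\max\{0,-\deg_Lf^*K_Z\}.
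\]
Let $g_1,\dots,g_e$ be the monomials in $y'$ of degree at most
$\deg X_{y'}$. By the Wronskian criterion, the kernel of the matrix
$(\partial^\beta g_i)_{|\beta|<e,\,i}$ is spanned by the $\K_Z$-linear
relations among the $g_i$. So the entries of $c(y')$ are, up to sign, ratios
of minors of this matrix. The height bound follows.
\end{proof}

\begin{prop}\label{prop:fib}
We can choose $f$ so that the following hold.
\begin{enumerate}
\item\label{f1} The general fiber is rationally connected, and
$\delta\lesssim1$.
\item\label{f2} $\deg_Lf^*\lambda\lesssim m$, $\ -\deg_Lf^*K_Z\lesssim m$,
and $m^d(L^d)\lesssim(\lambda^k)$.
\item\label{f3} If $k>0$, then $f_*\cO_Y(\lceil-\Delta_Y\rceil)$ has
rank one.
\end{enumerate}
\end{prop}

\begin{proof}
For each $\delta$, fix a small rational number $\eta=\eta(d,\delta)>0$, as
required below. We first find $f$ satisfying \eqref{f1} such that either $k=0$
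or $K_Z+\eta\lambda$ is big.

As $m\ge3$, the divisor $K_Y+\frac m2L$ is not pseudo-effective. Lemmas
\ref{lem:BAB} and \ref{lem:H} give a fibration satisfying \eqref{f1}.
If $k>0$ and $K_Z+\eta\lambda$ is not big, apply Lemma \ref{lem:BAB} to
$(Z,\frac\eta2\lambda)$ and compose $f$ with the resulting fibration.
The new fibers are rationally connected by \cite{GHS}. By Lemma
\ref{lem:heights} \eqref{h1}, the new $\delta$ is bounded in terms of the old
one. This process stops after at most $d$ steps.

We now have $-\deg_Lf^*K_Z\le\eta\deg_Lf^*\lambda$. So Lemma
\ref{lem:heights} \eqref{h2} gives
\[
\deg_Lf^*\lambda\lesssim_\delta m+\eta\deg_Lf^*\lambda .
\]
For $\eta$ small, this yields $\deg_Lf^*\lambda\lesssim_\delta m$, with a
constant independent of $\eta$. This proves the first two estimates of
\eqref{f2}. The third is Lemma \ref{lem:heights} \eqref{h1} for $Z_1=Z$.

For \eqref{f3}, choose $Z$ so high that every prime divisor of $V$ has image
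of codimension at most one in $Z$. The sheaf
$\mathcal E=f_*\cO_Y(\lceil-\Delta_Y\rceil)$ contains $1$. Suppose that its
generic stalk contains some $g\notin\K_Z$. We have
$\lceil-\Delta_Y\rceil=K_Y+L+\{\Delta_Y\}$, so Theorem
\ref{thm:tools} \eqref{wp} applies. As $K_Z+\eta\lambda$ is big, the sheaf
$({\rm Sym}^j\mathcal E)^{\vee\vee}\otimes\cO_Z(j\eta\lambda)$ is generically
generated by global sections for some $j>0$.

These sections define a linear subsystem of
$|j\lceil-\Delta_Y\rceil+j\eta f^*\lambda+E'|$, where $f(E')$ has codimension
at least two, so that $\deg_LE'=0$. Let $P$ be its moving part, made free.
By \eqref{eq:degs}, $\deg_LP\lesssim_\delta j(1+\eta m)$. Since
$mL\preceq H$, we get
\[
(P\cdot H^{r-1}\cdot Y_z)\lesssim_\delta j\Bigl(\frac1m+\eta\Bigr).
\]
On the generic fiber, the span of the system contains $1$ and $g^j$, and $g$
is not constant. So the left hand side is at least $j$. This is a
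contradiction when $\eta$ is small and $m$ is large.
\end{proof}

\subsection{Toroidal models and the base}\label{sec:tor}

We fix $f$ as in Proposition \ref{prop:fib}. First we add one coordinate which
detects the horizontal part of the boundary. The argument follows
\cite[Lemma 3.2]{HMX}.

\begin{lem}\label{lem:extra}
There is $y_{d+2}\in\K$ of height $\lesssim m$ with the following property.
Let $E$ be a prime divisor which dominates $Z$ and is not contracted by the
map $(y,c(y))$. If $y_1,\dots,y_{d+2}$ are regular along $E$, then $A(E)=1$.
\end{lem}

\begin{proof}
Let $H'=H+f^*\lambda$, represented by the pullbacks of the hyperplanes at
infinity. Let $\Sigma$ be the sum of the horizontal components of $\Delta_Y$
which are not contracted by $(y,c(y))$. Blowing up, we may assume that its
components $\Sigma_i$ are disjoint. A subsystem of $|H'|$ maps $\Sigma_i$
generically finitely to $\PP^{d-1}$, so $H^0(K_{\Sigma_i}+dH')\neq0$.
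Also $H^1(K_Y+dH')=0$ by Kawamata-Viehweg vanishing. Hence there is a $d$-form
$\sigma$ with poles bounded by $\Sigma+dH'$, which has a pole along every
$\Sigma_i\not\subset H'$. Put $y_{d+2}=\sigma/(dy_1\wedge\dots\wedge dy_d)$.
The zero divisor of the denominator has degree at most
$\deg_L(K_Y+(d+1)H)$. So $h(y_{d+2})\lesssim m$ by \eqref{eq:degs}.
If $E$ is as in the statement, then $E\not\subset H'$ and $\sigma$ is regular
along $E$. Thus $E\not\subset\Sigma$.
\end{proof}

Let $y'=(y,y_{d+2})$. By Lemma \ref{lem:heights} \eqref{h2}, $X_{y'}$ has
bounded degree, and the entries of $(y',c(y'))$ have heights $\lesssim m$.

Consider all geometrically integral subvarieties of $\A^{d+2}$ of such bounded
degree which project birationally to their images in $\A^{d+1}$. They are
parametrized by finitely many varieties with coordinates $c$. Apply Theorem
\ref{thm:tools} \eqref{adk} to compactifications of the universal families,
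and use Noetherian induction on the parameter spaces. We obtain a finite list,
depending only on $d$, of toroidal morphisms
\[
(\cY,\cD)\to(S,\partial S)
\]
with connected fibers. Here $\cY\setminus\cD$ is an open subset of a universal
family, on whose fibers $y$ is a locally closed embedding. For one member of
the list, $c(y')$ gives a $\K_Z$-point of $S\setminus\partial S$, whose fiber
has function field $\K$. Let $U$ be the complement of $\cD$ in this fiber, and
let $\psi\colon Y\to\cY$ be the induced morphism. Then
\begin{equation}\label{eq:U}
A(E)=1\ \text{ for every prime divisor }E\subset U,\qquad
\rank\Cl(U)\lesssim1 .
\end{equation}
The first statement is Lemma \ref{lem:extra}. The second holds because the
fiber is rationally connected and has bounded second Betti number.

For each member of the list, we fix a finite affine cover $\{\cY_\iota\}$ with
the following data: an equation $b_\iota$ of $\cD$, and units
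$\zeta_\iota=(\zeta_{\iota,1},\dots,\zeta_{\iota,r})$ on
$\cY_\iota\setminus\cD$ such that the $d\log\zeta_{\iota,i}$ form a basis of
the relative logarithmic differentials. We only use the charts which meet
$\psi(Y)$. The functions $b_\iota$ and $\zeta_{\iota,i}$ are locally given by
finitely many fixed rational expressions in $(y',c)$. So their pullbacks to
$\K$ have heights $\lesssim m$. In particular,
\begin{equation}\label{eq:chart}
\psi^*\cD\preceq mL,\qquad[\K:\K_Z(\zeta_\iota)]\lesssim1 .
\end{equation}
For an integral valuation $v$ of $\K$, put
\[
|v|:=v(\psi^*\cD)\in\Z_{\ge0}.
\]
If the center of $v$ on $\cY$ meets $\cY_\iota$, the integers
$v(\zeta_{\iota,i})$ have absolute values $\lesssim|v|$.

\begin{prop}\label{prop:base}
There are a rational number $\epsilon\gtrsim1/m$ and an exceptional sub-pair
$(Z,\Delta_Z)$ with $-(K_Z+\Delta_Z)\sim_\Q\epsilon\lambda$, whose log
discrepancy function $A_Z$ satisfies
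\begin{equation}\label{eq:key}
A_Z(v|_{\K_Z})+\epsilon|v|\le A(v)
\end{equation}
for every integral valuation $v$ of $\K$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:cut} \eqref{cut2}, there is a rational dimensional
constant $0<a<1$ such that $(Y,\Delta_Y+2D)$ is klt for all effective
$D\sim_\Q aL$. By \eqref{eq:chart} and Proposition \ref{prop:fib} \eqref{f2},
there are $\epsilon\gtrsim1/m$ and $G_1\ge0$ with
\[
aL\sim_\Q\epsilon\psi^*\cD+4\epsilon f^*\lambda+G_1 .
\]
Choose $0\le G_2\sim_\Q(1-a)L$ with $(Y,\Delta_Y+2G_2)$ klt, and put
$\Theta=\Delta_Y+\epsilon\psi^*\cD+G_1+G_2$. Then
$K_Y+\Theta\sim_\Q-4\epsilon f^*\lambda$. The sub-pair
$(Y,\Theta+4\epsilon f^*D)$ is klt for every effective $D\sim_\Q\lambda$, and
\[
0\le A_{Y,\Theta}(v)\le A(v)-\epsilon|v|.
\]
This proves \eqref{eq:key} when $v|_{\K_Z}=0$, and settles the case $k=0$.

Let $k>0$. Since $\Theta\ge\Delta_Y$, Proposition \ref{prop:fib} \eqref{f3}
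allows us to apply Theorem \ref{thm:tools} \eqref{cbf}. We get
$K_Z+\Theta_Z+M_Z\sim_\Q-4\epsilon\lambda$, and $(Z,\Theta_Z+4\epsilon D)$ is
klt for every effective $D\sim_\Q\lambda$. Choose
$0\le D_1\sim_\Q M_Z+3\epsilon\lambda$ with $(Z,\Theta_Z+2D_1)$ klt.
Then $\Delta_Z=\Theta_Z+D_1$ is exceptional, and
$A_Z(v|_{\K_Z})\le A_{Y,\Theta}(v)$.
\end{proof}

\subsection{Counting the valuations}\label{sec:count}

We show that every valuation with $A(v)\le1$ is toroidal or is one step away
from a toroidal one. The reason is that $L$ has degree $\lesssim1/m$ on the
fibers.

Fix $0\le G\sim_\Q L$ with $(V,\Delta+2G)$ klt, and $j>0$ with $jG$ Cartier.
The log discrepancy function $A_G$ of $(V,\Delta+G)$ satisfies
$\frac12A\le A_G\le A$. Let $G_U$ be the trace on $U$ of the pullback of $G$.
For each chart, let $\Phi_\iota\in\K_Z[\zeta_\iota]$ be the equation of the
pushforward of $jG_U$ under the \'etale map
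$\zeta_\iota\colon U\cap\cY_\iota\to\G_m^r$. The polar divisors of the
$\zeta_{\iota,i}$ are $\preceq H$, and $mL\preceq H$, and $\delta\lesssim1$.
Hence
\begin{equation}\label{eq:Phi}
\deg\Phi_\iota\lesssim j/m .
\end{equation}
As $m$ is large, we may assume $\deg\Phi_\iota\le j/4$.

Let $v$ be an integral valuation of $\K$, and $w=v|_{\K_Z}$. If
$w=\ell\cdot\ord_F$, let $\Lambda$ be the valuation ring of $F$, with
uniformizer $\pi$ and with its closed point as the boundary. If $w=0$, let
$\Lambda=\K_Z$. The saturated logarithmic base change of
$(\cY,\cD)\to(S,\partial S)$ to $\Lambda$ is log smooth, hence log regular
\cite{Kato}. We fix a toroidal resolution $(Y_\Lambda,\partial)$ of it, which
is the identity if the base change is already snc. It is proper over
$\Lambda$, and $Y_\Lambda\setminus\partial=U$.

Let $A_\partial(v)\in\Z_{\ge0}$ be the log discrepancy for
$(Y_\Lambda,\partial)$. Let $v_0$ be the monomial valuation which has the same
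values as $v$ on the components of $\partial$ through the center of $v$.
Then $v_0$ is integral, $v_0|_{\K_Z}=w$ and $|v_0|=|v|$. Moreover, $v=v_0$ if
$A_\partial(v)=0$.

Choose a chart which meets the center of $v$, and drop $\iota$ from the
notation. Put $\K'=\K_Z(\zeta)$ and $\vec u=(v(\zeta_i))_i\in\Z^r$.
Let $T_\Lambda$ be the spectrum of the $\Lambda$-algebra generated by those
Laurent monomials in $\zeta$ (and $\pi$, if $w\ne0$) on which $v\ge0$.
It is the regular toric model of $\K'$ given by a single ray. Its boundary
$D_T$ is a single torus orbit, which is empty if $w=0$ and $\vec u=0$.
If $D_T\neq\emptyset$, write $\Phi$ as a monomial times a regular function
$\Phi_1$ with $\overline\Phi:=\Phi_1|_{D_T}\neq0$.

Over the algebraic closure of the residue field of $\Lambda$, an orbit map
$\G_m^r\to D_T$ is smooth and surjective. It pulls $\overline\Phi$ back to a
monomial times a polynomial of degree at most $\deg\Phi$. So $\overline\Phi$
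has multiplicity at most $\deg\Phi$ at every point, and
\begin{equation}\label{eq:factors}
\sum_{\Gamma\subset D_T}\ord_\Gamma\overline\Phi\le\deg\Phi,
\end{equation}
where $\Gamma$ runs over the prime divisors of $D_T$.

\begin{lem}\label{lem:step}
If $v\ne0$ and $A(v)\le1$, then one of the following holds.
\begin{enumerate}
\item\label{s1} $v=v_0$, and $v|_{\K'}$ is determined by $w$ and $\vec u$.
\item\label{s2} $v_0=0$, and $v$ is the order along a prime divisor of $U$.
\item\label{s3} $v_0\neq0$, and $v|_{\K'}$ is determined by $w$, $\vec u$ and
a prime divisor $\Gamma\subset D_T$ with
$\ord_\Gamma\overline\Phi\ge\frac j2A(v_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the wedge product of $\bigwedge_id\log\zeta_i$ with a generator of the
log canonical module of $\Lambda$. It generates the log canonical sheaf of
$(Y_\Lambda,\partial)$ over our chart, and also that of $(T_\Lambda,D_T)$.
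Hence $v|_{\K'}$ has log discrepancy $A_\partial(v)$ for $(T_\Lambda,D_T)$.
Likewise $v_0|_{\K'}$ has log discrepancy $0$. So it is the multiple of
$\ord_{D_T}$ prescribed by $w$ and $\vec u$, and it is trivial if $D_T$ is
empty.

By the multiplicity bound and inversion of adjunction (or by the multiplicity
bound for $\Phi$ itself if $D_T=\emptyset$),
\[
v(\Phi)-v_0(\Phi)\le\deg\Phi\cdot A_\partial(v).
\]
By \eqref{eq:U}, the crepant boundary of $(V,\Delta+G)$ on $Y_\Lambda$ is the
closure of $G_U$ plus a divisor supported on $\partial$. The difference
$v-v_0$ vanishes on the components of $\partial$ and is nonnegative on
effective divisors. Also $\dv(\Phi)\ge jG_U$ on our chart of $U$. Therefore
\[
1\ge A_G(v)\ge\frac12A(v_0)+A_\partial(v)-\frac{v(\Phi)-v_0(\Phi)}j
\ge\frac34A_\partial(v).
\]
So $A_\partial(v)$ is $0$ or $1$. If it is $0$, we are in case \eqref{s1}.
If it is $1$ and $v_0=0$, we are in case \eqref{s2}.

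Otherwise, the inequality gives $v(\Phi_1)\ge\frac j2A(v_0)$.
Let $z,z_1,\dots,z_e$ be regular parameters at the generic point of the center
of $v|_{\K'}$, with $D_T=\{z=0\}$. Then $e\ge1$ and
$1=A_\partial(v)\ge\sum_iv(z_i)$, with equality only for a monomial valuation.
So $e=1$, and the center is a prime divisor $\Gamma\subset D_T$. For any choice
of $z_1$, the valuation $v|_{\K'}$ is monomial with $v(z_1)=1$. It is thus
determined by $w$, $\vec u$ and $\Gamma$, and it satisfies
$v(\Phi_1)\le\ord_\Gamma\overline\Phi$.
\end{proof}

\begin{proof}[Proof of $({\rm A}_d)$]
Let $\cP_Z$ and $O_Z$ be as in Definition \ref{def:exc} for $(Z,\Delta_Z)$.
Suppose that $v$ is integral and $(v,1)$ has a center on $\Spec R$.
By Proposition \ref{prop:cut} \eqref{cut4} and \eqref{eq:key}, its restriction
$w$ is either $0$, or $\ell\cdot\ord_F$ with $F\in\cP_Z$ and
$\ell\le1/A_Z(F)$. Applying this to the invariant prime divisors of
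$\Spec R$, we get $O_Z\subset R_0$. Let $\fm\subset O_Z$ be the ideal of the
functions which vanish at $x$. For $v\in\cV_x$, the divisor $F$ then lies in
$\cP_{Z,\fm}$. Put $N_Z=N(\cP_{Z,\fm})$. We divide $\cV_x$ into three parts.

\emph{(i) Those $v$ with $|v|\ge1$.}
Here $A(v_0)\ge\epsilon\gtrsim1/m$ by \eqref{eq:key}. Fix $w$, the chart and
$\vec u$. By Lemma \ref{lem:step}, \eqref{eq:Phi} and \eqref{eq:factors},
there are $\lesssim1$ possibilities for $v|_{\K'}$. By \eqref{eq:chart}, the
same holds for $v$. The entries of $\vec u$ have absolute values
$\lesssim|v|$, and $1\le|v|\lesssim m(1-A_Z(w))$ by \eqref{eq:key}.
So the number of $v$ over a given $w$ is $\lesssim m^r(1-A_Z(w))$. Since
\[
\sum_{1\le\ell\le1/A_Z(F)}(1-\ell A_Z(F))\le\frac1{A_Z(F)}-1,
\]
this part has $\lesssim m^r(1+N_Z)$ elements.

Now suppose $|v|=0$ and $w=\ell\cdot\ord_F$. Then $\Spec\Lambda$ maps into
$S\setminus\partial S$, so the special fiber of $Y_\Lambda$ is smooth and
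irreducible. Let $v_F$ be the order along it. We have $v_0=\ell v_F$ and
$\vec u=0$, and $A(v_F)\ge A_Z(F)$.

\emph{(ii) Those $v$ with $|v|=0$, $w\neq0$ and $v\ne v_F$.}
There are at most $N_Z$ valuations $\ell v_F$ with $\ell\ge2$. The others are
in case \eqref{s3} of Lemma \ref{lem:step}, where now $D_T$ and
$\overline\Phi$ do not depend on $\ell$. Fix $F$ and the chart.
By \eqref{eq:factors}, the number of pairs $(\ell,\Gamma)$ with
$\ord_\Gamma\overline\Phi\ge\frac j2\ell A_Z(F)$ is at most
\[
\Bigl\lfloor\frac{2\deg\Phi}{jA_Z(F)}\Bigr\rfloor\le
\Bigl\lfloor\frac1{2A_Z(F)}\Bigr\rfloor\le\frac1{A_Z(F)}-1 .
\]
So this part has $\lesssim N_Z$ elements.

\emph{(iii) The rest.} This is a set $\cV'$ of valuations $v_F$ and of prime
divisors of $U$. A function $g\in\K_Z^\times$ has $v_F(g)=\ord_F(g)$ and is a
unit on $U$. So the $v_F$ generate a subgroup of $\Cl(\cV')$ of rank at most
$\rho(\cP_{Z,\fm})$. The quotient by this subgroup is a quotient of $\Cl(U)$.
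By \eqref{eq:U}, $\rho(\cV')\lesssim1+N_Z$.

By Lemma \ref{lem:rhocone}, we conclude $\rho(x)\lesssim m^r(1+N_Z)$.
Since $k<d$ and $\epsilon^k(\lambda^k)\lesssim1$, the statement $({\rm B}_k)$
gives $1+N_Z\lesssim m^k/(\lambda^k)$. By Propositions
\ref{prop:fib} \eqref{f2} and \ref{prop:cut} \eqref{cut1},
\[
\rho(x)\lesssim\frac{m^d}{(\lambda^k)}\lesssim\frac1{(L^d)}
\lesssim\frac1{\vvol(x)} .
\]
This proves $({\rm A}_d)$, and hence Theorem \ref{thm:main}.
\end{proof}

\subsection{Fano varieties and Sasaki-Einstein manifolds}

\begin{proof}[Proof of the inequalities in the Main Theorem]
(1) is contained in $({\rm C}_n)$.

(2) Put $L=-(K_X+\Delta)$ and $a=\min\{\alpha,1\}$. Choose a rational number
$\epsilon\in[a/4,a/2)$, and $0\le G\sim_\Q(1-\epsilon)L$ with $(X,\Delta+2G)$
klt. Then $(X,\Delta+G)$ is exceptional, with anti-log-canonical class
$\epsilon L$. Its log discrepancies are at most those of $(X,\Delta)$.
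So $({\rm B}_n)$ gives the claim. A K-semistable pair has
$\alpha\ge1/(n+1)$ (\cite{FO, BJ}).

(3) The cone $X$ over $M$ is a K-semistable Fano cone. Its vertex $x$ has
$\vvol(x)=n^n\Vol(M)/\Vol(S^{2n-1})$ (\cite{MSY, CS18, LX}).
A rational Reeb vector presents $X\setminus\{x\}$ as a Seifert
$\G_m$-bundle over a log Fano orbifold $B$. Then
$b_2(M)=b_2(B)-1=\rank\Cl(B)-1=\rank\Cl(\cO_{X,x})$, and (1) applies.
\end{proof}

\subsection{Examples}\label{sec:ex}

The following examples show that the exponents are optimal.

\begin{ex}\label{ex:local}
The singularity $\{uv=z^q\}\times\A^{n-2}$ has $q-1$ crepant divisors and
normalized volume $n^n/q$. For $n\ge3$, the terminal singularity
$\{uv=z^q+w^q\}\times\A^{n-3}$ has a class group of rank $q-1$. It specializes
to the first singularity, so its normalized volume is at least $n^n/q$ by
\cite{BL}. Thus each of the two terms in Main Theorem (1) can have
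order $1/\vvol$.
\end{ex}

\begin{ex}
Let $p\ge3$ be odd and $S_p=\{uv=z^{2p}+w^{2p}\}\subset\PP(p,p,1,1)$.
The cone over it has a Ricci-flat K\"ahler cone metric \cite{CS19}.
Its Reeb vector is symmetric in $u$ and $v$, so $S_p$ is a K\"ahler-Einstein
orbifold. It has Picard number $2p$ and degree $8/p$. The products
$S_p\times\PP^{n-2}$ show that Main Theorem (2) is optimal.

The two singular points of $S_p$ have type $\frac1p(1,1)$, and their local
groups act faithfully on the canonical line. So, for $n\ge3$, the unit circle
bundle of the canonical bundle of $S_p\times\PP^{n-3}$ is a smooth
Sasaki-Einstein manifold of dimension $2n-1$. It has $b_2\ge2p-1$, and its
volume is $1/p$ times a dimensional constant. So Main Theorem (3) is optimal.
\end{ex}

\section{Discussions}

\subsection{The constant}
Our constants come from boundedness theorems and from the finite list in
\S\ref{sec:tor}. The cone $\{uv=z^q+w^q\}$ has $\rho(x)=q-1$ and
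$\vvol(x)=32/q$, which suggests the following.

\begin{Ques}
Does every $3$-dimensional klt singularity without boundary satisfy
$(\rho(x)+1)\,\vvol(x)\le32$?
\end{Ques}

\subsection{Higher Betti numbers}
The linear bound does not extend to all Betti numbers of links.
The singularity $\{uv=z_1^q+\dots+z_{n-1}^q\}$ has normalized volume at least
$n^n/q$, as in Example \ref{ex:local}, while $b_{n-1}$ of its link grows
like $q^{n-2}$.

\begin{Ques}
For a Sasaki-Einstein manifold $M$ of dimension $2n-1$ and $3\le i\le n-1$,
is it true that $b_i(M)\lesssim\Vol(M)^{-(i-1)}$?
\end{Ques}

\end{document}
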